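\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\m}{{\mathfrak{m}}}
\newcommand{\n}{{\mathfrak{n}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ov}{\overline}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\cExt}{\mathcal{E}\mathit{xt}}
\newcommand{\syz}{\operatorname{syz}}
\newcommand{\gr}{\operatorname{gr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
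\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{thm}

\begin{document}

\title[Finite Cohen--Macaulay type in dimension three]
{Local rings of finite Cohen--Macaulay type in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In the 1980s Auslander and Reiten found two three-dimensional
Cohen--Macaulay local rings which have finite Cohen--Macaulay type and
are not Gorenstein: the completed cones over the Veronese surface and
over the cubic scroll. We prove that over an algebraically closed field
there are no other complete examples. No grading is assumed, and the
proof works in every characteristic. In characteristic zero it follows
that a complete three-dimensional Cohen--Macaulay singularity has finite
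Cohen--Macaulay type exactly when it is a simple hypersurface
singularity or one of these two cones. The proof uses modules of finite
length over the endomorphism ring of a representation generator to
control the blow-up of the anticanonical module.
\end{abstract}

\maketitle

A Cohen--Macaulay (CM) local ring has \emph{finite CM type} if its
indecomposable maximal Cohen--Macaulay (MCM) modules fall into finitely
many isomorphism classes. Over an algebraically closed field $k$ of
characteristic zero, the known complete examples of dimension greater
than two come from two theorems.

\begin{ThmA}[{\cite{Herzog, BGS, Knorrer}}]
A complete Gorenstein local $k$-algebra of positive dimension with
residue field $k$ has finite CM type if and only if it is regular or a
simple hypersurface singularity, of type $A_n$, $D_n$, $E_6$, $E_7$ or
$E_8$.
\end{ThmA}

\begin{ThmB}[{\cite{AR}}]
The three-dimensional non-Gorenstein rings
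$$
k[\![a^2,ab,b^2,ac,bc,c^2]\!] \qquad\text{and}\qquad
k[\![x,y,z,u,v]\!]\Big/I_2\begin{pmatrix} x&y&u\\ y&z&v\end{pmatrix}
$$
have finite CM type.
\end{ThmB}

Here $I_2$ is the ideal of $2\times2$ minors. In dimensions one and two
the corresponding classifications have long been complete, and it has
been an open problem since the appearance of Theorem~B to decide whether
its two rings have any companions; see \cite{Schreyer},
\cite[Ch.~16]{Yoshino} and \cite[Ch.~16]{LW}. Auslander and Reiten
\cite{AR} ruled out further non-Gorenstein examples of dimension at
least three among scrolls and among quotients by finite groups. Eisenbud
and Herzog \cite{EH} ruled them out among standard graded rings. For
general three-dimensional local rings of finite CM type I know of no
earlier bound even on the multiplicity.

We solve the problem in dimension three. Theorem~\ref{main} says that a
complete three-dimensional CM local ring of finite CM type, with
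algebraically closed residue field, is either Gorenstein or has one of
the two forms in Theorem~B. This holds in all characteristics, and with
the appropriate wording also in mixed characteristic. Together with
Theorems~A and~B it gives the full list in characteristic zero
(Corollary~\ref{list}).

A related point of view appears in Leuschke \cite{Leuschke}. He shows that if
$M$ is the direct sum of the indecomposable MCM modules over a ring $R$
of finite CM type, then $A=\End_R(M)^{op}$ has finite global dimension,
and he treats $A$ as a substitute for a resolution of singularities,
accessible through projectivization. Some objects in our proof can be viewed as points of the
exceptional fibre of this substitute. They are $A$-modules of finite
length, indexed by the projective space of quotients of
$\omega^*/\m\omega^*$, where $\omega$ is the canonical module. As in the
one-dimensional part of \cite{Leuschke}, the main tool is a chain which
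starts at $R$, is built by iterating a $\Hom$ construction, and has to
stop. The chain is studied in Section~\ref{orbit}. In
Section~\ref{points} we compare it with the projective resolution of one
simple $A$-module, and deduce that $\omega^*$ has at most three
generators.

Section~\ref{blowup} passes from $A$ to an actual partial resolution,
the blow-up of $\omega^*$. It turns out to have only isolated
hypersurface singularities, and its exceptional fibre is a plane with
one of two possible conormal sheaves. In Section~\ref{classification} we
recover $R$ from that sheaf.

Several classical devices are borrowed along the way.
Lemma~\ref{quadrics} uses Tate's adjunction of variables \cite{Tate}.
Cutting down a support by a mapping cone, in Proposition~\ref{finite},
imitates Carlson's construction for group algebras \cite{Carlson}. The
complex in Lemma~\ref{Y} is an approximation complex in the sense of
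\cite{HSV}. Detecting hypersurfaces by bounded Betti numbers is Herzog's
method for Theorem~A. The final study of the exceptional fibre is
modelled on the work of Mori \cite{Mori} and Cutkosky \cite{Cutkosky} on
threefold contractions.

Modules over local rings are finitely generated, and the zero module
counts as MCM. We write $N^*=\Hom_R(N,R)$ and $N^\vee=\Hom_R(N,\omega)$,
and $\syz N$ for the kernel of a minimal free cover of $N$. A bar
denotes reduction modulo $\m$.

\section{The orbit of the free module}\label{orbit}

Until the end of the proof of Theorem~\ref{main}, $(R,\m,k)$ is a
complete CM local ring of dimension three and of finite CM type, $k$ is
algebraically closed, and $R$ is not Gorenstein.

By a theorem of Auslander \cite{Auslander}, the punctured spectrum $U$
of $R$ is regular. Thus $R$ is a normal domain; let $K$ be its quotient
field. As $U$ has dimension two, restriction to $U$ identifies reflexive
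$R$-modules with vector bundles on $U$. A reflexive module $N$ is MCM if
and only if $H^1(U,N)=0$. A first syzygy of a reflexive module is always
MCM. We extend maps between torsion-free modules $K$-linearly without
changing notation.

Fix a fractional ideal representing $\omega$, and put
$L=(R:_K\omega)\cong\omega^*$. Let $s+1$ be the minimal number of
generators of $L$. Since $R$ is not Gorenstein, $s\geq1$. For a
reflexive module $N$ put
$$
N^+=\Hom_R(\omega,N)=\{y\in N\otimes K : \omega y\subseteq N\}.
$$
This is the reflexive module whose restriction to $U$ is $N\otimes L$.
In particular $(N^+)^*\cong N^\vee$, and $T^+=LT$ for $T$ free. We also
define MCM modules
$$
\sigma N=\syz(N^+), \qquad \tau N=(\syz(N^*))^\vee .
$$
Both constructions respect direct sums, and $\sigma\omega=0$. On MCM
modules $\tau$ is the Auslander--Reiten translate. The next two lemmas
are standard; we prove them in the form we need.

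\begin{lemma}\label{dual}
Let $N$ be MCM and let $0\to N'\to T\to N^+\to0$ be exact, with $T$
free. Then $N'$ is MCM and
$$
0\to N^\vee\to T^*\to (N')^*\to0
$$
is exact. If $\omega$ is not a summand of $N$, then $T^*\to(N')^*$ is a
minimal free cover.
\end{lemma}

\begin{proof}
The dual sequence is exact on $U$, and $H^1(U,N^\vee)=0$. If $\omega$ is
not a summand of $N$, then $N^\vee$ has no nonzero free summand, and so
lies in $\m T^*$.
\end{proof}

\begin{lemma}\label{bijection}
On isomorphism classes, $\sigma$ is a bijection from the indecomposable
MCM modules other than $\omega$ to those other than $R$, with inverse
$\tau$. Suppose that $f:N\to N'$ is a map between indecomposable MCM
modules other than $\omega$, and that a lifting of $f:N^+\to (N')^+$ to
minimal free covers induces an isomorphism $\sigma N\to\sigma N'$. Then
$f$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $N\not\cong\omega$ be an indecomposable MCM module and $T\to N^+$ a
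minimal cover. Lemma~\ref{dual} gives $\tau\sigma N\cong N$. Every map
$\sigma N\to R$ extends to $T$, and $\sigma N\subseteq\m T$, so
$\sigma N$ has no nonzero free summand. Since $\tau$ kills no nonfree
MCM module, $\sigma N$ is indecomposable. Thus $\sigma$ is an injection
between two finite sets of the same size.

In the second statement, the dual of the lifting is a map of minimal
covers over an isomorphism, by Lemma~\ref{dual}. So the lifting is an
isomorphism, and hence so is $N^+\to(N')^+$. Therefore $f$ is an
isomorphism on $U$, which suffices.
\end{proof}

Since $\sigma$ is injective on indecomposables and never takes the value
$R$, the modules $X_i=\sigma^iR$ form a finite chain
\begin{equation}\label{chain}\tag{$\ddagger$}
R=X_0,\ X_1,\ \dots,\ X_n\cong\omega \qquad (n\geq1)
\end{equation}
of pairwise nonisomorphic indecomposables. The indecomposable MCM
modules outside this chain are permuted by $\sigma$.

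\begin{defn}
A \emph{linear complex} is a sequence of free modules $T_i$, together
with a differential $d:T_{i+1}\otimes K\to T_i\otimes K$, such that
$d(T_{i+1})\subseteq LT_i$. In other words, it is a sequence of matrices
over $L$ whose consecutive products vanish in $K$.

Let $N=N_0$ be reflexive. For $i\geq0$ choose a surjection
$d:T_{i+1}\to N_i^+$ from a free module, and let $N_{i+1}$ be its
kernel. The resulting linear complex $(T_i)_{i\geq1}$ is a
\emph{twisted resolution} of $N$. For $i\geq1$ it satisfies
\begin{equation}\label{exact}
d(T_{i+1})=\{t\in LT_i: dt=0\}.
\end{equation}
It is \emph{minimal} if all the surjections are minimal covers, and then
$N_i=\sigma^iN$.
\end{defn}

Conversely, suppose that a linear complex satisfies \eqref{exact} for
all $i\geq a$. Then $\ker(d|_{T_a})$ is reflexive, and $(T_i)_{i>a}$ is
a twisted resolution of it.

Let $(F_i)_{i\geq1}$ be the minimal twisted resolution of $R$, and put
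$F_0=R$, with $d(F_0)=0$. The linear complex $F=(F_i)_{i\geq0}$
satisfies \eqref{exact} for all $i\geq0$. By \eqref{chain} it is finite:
$F_{n+1}\cong R$, and $F_i=0$ for $i>n+1$.

Let $E=\Proj\Sym_k(\ov L)\cong\PP^s_k$. A closed point of $E$ is a
nonzero $R$-linear map $p:L\to k$, up to a scalar; we write $p\in E$.
For a linear complex $T$, applying $p$ to the entries of $d$ gives maps
$d_p:\ov T_{i+1}\to\ov T_i$. The finiteness of $F$ forces these to form
a complex.

\begin{lemma}\label{quadrics}
Let $l_j,l_j'\in L$ satisfy $\sum_j l_jl_j'=0$ in $K$. Then
$\sum_jp(l_j)p(l_j')=0$ for every $p\in E$. In particular, $d_p^2=0$ in
every linear complex.
\end{lemma}

\begin{proof}
Let $C$ be the $R$-algebra with exterior variables $e_j$ of degree one
and a divided power variable $w$ of degree two. Put $\zeta=\sum l_je_j$.
The derivation given by $de_j=l_j'$ and $dw^{(i)}=\zeta w^{(i-1)}$ makes
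$C$ a linear complex, since $d\zeta=0$ and $\zeta^2=0$. With
$q=\sum p(l_j)p(l_j')$ we have $d_p^2w^{(i)}=q\,w^{(i-1)}$.

Using \eqref{exact}, extend the identity $C_0\to F_0$ to $R$-linear maps
$f:C_i\to F_i$ with $df=fd$. Then $d_p\ov f=\ov fd_p$, so
$$
q^i=\ov f\big(d_p^{2i}w^{(i)}\big)=d_p^{2i}\,\ov f(w^{(i)}).
$$
The right side is zero once $2i>n+1$.
\end{proof}

\begin{lemma}\label{Fexact}
The complex $(\ov F,d_p)$ is exact for every $p\in E$. Moreover
$s\leq n$.
\end{lemma}

\begin{proof}
Choose $l\in L$ with $p(l)=1$. We construct $R$-linear maps
$h:F_i\to F_{i+1}$ with $dh+hd=l$. If they are defined below degree $i$,
then $l-hd$ sends $F_i$ to cycles in $LF_i$, and so lifts to $F_{i+1}$
by \eqref{exact}. Now $d_p\ov h+\ov hd_p=1$, which proves exactness.

It follows that
$$
0\to\ov F_{n+1}\otimes\cO_E(-n-1)\to\cdots\to\ov F_1\otimes\cO_E(-1)
\to\cO_E\to0
$$
is an exact complex on $E$. If $n<s$, then $\cO_E$ is its only term with
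nonzero Euler characteristic, which is impossible.
\end{proof}

\section{Points of the endomorphism ring}\label{points}

Let $M$ be the direct sum of the indecomposable MCM modules and
$A=\End_R(M)^{op}$. By projectivization, $\Hom_R(M,-)$ identifies MCM
$R$-modules with finitely generated projective $A$-modules, so additive
functors on MCM modules amount to left or right $A$-modules. We use the
language of functors.

The ring $A$ has global dimension three \cite[\S2]{Leuschke}. What we
need is the precise form of the resolution of the simple $A$-module
attached to a nonfree indecomposable $X$. It is obtained by applying
$\Hom_R(M,-)$ to the \emph{almost split sequence}
$$
0\to\tau X\xrightarrow{\ \iota\ }W\xrightarrow{\ \rho\ }X\to0 .
$$
This is a nonsplit exact sequence of MCM modules with two properties:
every map from an MCM module to $X$ which is not a split surjection
factors through $\rho$, and every map from $\tau X$ to an MCM module
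which is not a split injection factors through $\iota$. See
\cite{Auslander} or \cite[Chs.~2 and~3]{Yoshino}.

For $N$ MCM, put
$$
P(N)=N^+\otimes_Rk, \qquad I(N)=\Hom_R(N^*,k).
$$
These are covariant functors with values in finite-dimensional vector
spaces. Each $p\in E$ gives a natural transformation, linear in $p$,
$$
\delta_p:P(N)\to I(N), \qquad \delta_p(\ov y)(\varphi)=p(\varphi(y)).
$$
Its image is the $A$-module which we think of as a point of the
exceptional fibre. Let $Z_p(N)$ be the kernel of $\delta_p$, and put
$$
B_p(N)=\Big\{\sum_j p(l_j)\,\ov y_j\ :\ l_j\in L,\ y_j\in N^+,\
\sum_j l_jy_j=0\Big\}.
$$
Both are subfunctors of $P$. Lemma~\ref{quadrics}, applied to the
relations $\sum l_j\varphi(y_j)=0$, shows that $B_p\subseteq Z_p$. Set
$$
H_p(N)=Z_p(N)/B_p(N), \qquad \Sigma(N)=\{p\in E: H_p(N)\neq0\}.
$$
Clearly $\Sigma(N\oplus N')=\Sigma(N)\cup\Sigma(N')$.

\begin{lemma}\label{homology}
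Let $T$ be a twisted resolution, not necessarily minimal, of an MCM
module $N$. For $i\geq1$, the homology of $(\ov T,d_p)$ at
$\ov T_{i+1}$ is $H_p(N_i)$.
\end{lemma}

\begin{proof}
The map $d_p$ is the composite
$$
\ov T_{i+1}\to P(N_i)\xrightarrow{\ \delta_p\ }I(N_i)\to
I(T_i)=\ov T_i .
$$
The first map is surjective, and the last is injective by
Lemma~\ref{dual}. So the cycles form the preimage of $Z_p(N_i)$.

By \eqref{exact}, the boundaries are the elements $\sum p(l_j)\ov t_j$
with $t_j\in T_{i+1}$ and $\sum l_j\,dt_j=0$. They map onto $B_p(N_i)$.
Taking a single $t\in N_{i+1}$ and $p(l)=1$, we see that they also
contain the kernel of $\ov T_{i+1}\to P(N_i)$. So they form the preimage
of $B_p(N_i)$.
\end{proof}

\begin{prop}\label{finite}
The set $\Sigma(N)$ is finite for every MCM module $N$.
\end{prop}

\begin{proof}
We may assume $N$ indecomposable. If $l,y\in L$ satisfy $p(l)=1$ and
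$p(y)=0$, then the relation $ly-yl=0$ shows $\ov y\in B_p(R)$. Hence
$\Sigma(R)$ is empty. The sets $\Sigma(X_i)$ with $i\geq1$ are empty by
Lemmas~\ref{Fexact} and~\ref{homology}. So assume that $N$ is outside
the chain \eqref{chain}, and let $T$ be its minimal twisted resolution.
Then $N\cong N_r$ for some $r\geq4$. Put
$\Sigma=\Sigma(N_r)\cup\Sigma(N_{r+1})$.

For $l\in L$, form the cone of multiplication by $l$:
$$
T_i'=T_{i+1}\oplus T_i, \qquad d'(a,b)=(da+lb,\,-db).
$$
This is again a linear complex, and it satisfies \eqref{exact} for
$i\geq2$. Indeed, let $(a,b)\in LT_i'$ be a cycle. Write $b=-db'$ with
$b'\in T_{i+1}$. Then $a-lb'$ is a cycle in $LT_{i+1}$, so it equals
$da'$ for some $a'\in T_{i+2}$, and $(a,b)=d'(a',b')$.

The modules $N_i'=\ker(d'|_{T_i'})$ are therefore MCM for $i\geq3$. By
Lemma~\ref{homology}, $H_p(N_r')$ is the homology of $(\ov{T'},d_p')$ in
degree $r+1$. This complex is the cone of the scalar $p(l)$. Its
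homology in degree $r+1$ is zero if $p(l)\neq0$, and is
$H_p(N_{r+1})\oplus H_p(N_r)$ if $p(l)=0$. Thus
$$
\Sigma(N_r')=\{p\in\Sigma: p(l)=0\}.
$$
Since $R$ has finite CM type, only finitely many sets can occur on the
left as $l$ varies. The sets on the right separate the points of
$\Sigma$. Hence $\Sigma$ is finite.
\end{proof}

The following bound is the main step.

\begin{prop}\label{three}
The module $L$ is generated by at most three elements; that is,
$s\leq2$.
\end{prop}

\begin{proof}
Suppose $s\geq3$. Then $n\geq3$ by Lemma~\ref{Fexact}. Consider the
almost split sequence
$$
0\to X_{n-2}\xrightarrow{\ \iota\ }W\xrightarrow{\ \rho\ }X_{n-1}\to0 .
$$
We will show that $\Sigma(W)$ is infinite. By minimality of $F$ and
Lemma~\ref{dual}, we have $P(X_i)=\ov F_{i+1}$ and $I(X_i)=\ov F_i$ for
$0\leq i\leq n$. Under these identifications $\delta_p$ is $d_p$.

We first claim that
\begin{equation}\label{killed}
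P(\rho)\big(B_p(W)\big)=0 \qquad\text{for all } p\in E.
\end{equation}
Let $T\to W^+$ be a minimal cover, and lift $\rho$ to a map $T\to F_n$.
It induces $g:\sigma W\to X_n\cong\omega$. If $g$ were a split
surjection, it would restrict to an isomorphism on $\sigma W'$ for some
indecomposable summand $W'$ of $W$. Then $\rho$ would split, by
Lemma~\ref{bijection}. So $g$ is not a split surjection, which means
that it sends $(\sigma W)^+=\Hom_R(\omega,\sigma W)$ into $\m X_n^+$.
Now $B_p(W)$ is the image of $(\sigma W)^+$ under $p:LT\to\ov T$, and
$p:LF_n\to\ov F_n$ kills $\m X_n^+$. This proves \eqref{killed}.

Next we look for elements of $Z_p(W)$ which $P(\rho)$ does not kill. As
$X_{n-1}\not\cong\omega$, every map $\omega\to X_{n-1}$ factors through
$\rho$. So $P(\rho)$ is surjective; fix a linear section $\gamma$ of it.
As $X_{n-2}\not\cong R$, every map $X_{n-2}\to R$ factors through
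$\iota$, so
$$
0\to I(X_{n-2})\xrightarrow{I(\iota)}I(W)\xrightarrow{I(\rho)}I(X_{n-1})
$$
is exact. Let $z(p)\in\ov F_n=P(X_{n-1})$ be the image under $d_p$ of a
fixed generator of $\ov F_{n+1}$. By Lemma~\ref{Fexact}, $z(p)\neq0$ and
$\delta_pz(p)=0$. Hence there is a unique $y(p)\in\ov F_{n-2}$ with
$$
\delta_p\gamma z(p)=I(\iota)y(p).
$$
Put $c(p)=d_py(p)\in\ov F_{n-3}$. The maps $z$, $y$ and $c$ are
homogeneous polynomial functions of $p$, of degrees one, two and three.

Suppose $c(p)=0$. By Lemma~\ref{Fexact}, $y(p)=\delta_px$ for some
$x\in P(X_{n-2})$. The element $\gamma z(p)-P(\iota)x$ lies in $Z_p(W)$,
and $P(\rho)$ sends it to $z(p)\neq0$. By \eqref{killed} it is not in
$B_p(W)$. Thus every zero of $c$ lies in $\Sigma(W)$.

If $n=3$, then $c$ takes values in $\ov F_0=k$. A single cubic form has
infinitely many zeros on $\PP^s_k$.

If $n\geq4$, we show that $c$ vanishes identically. Let
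$\varphi:F_{n-3}\to R=F_0$ be any map, and choose
$\varphi_1:F_{n-2}\to F_1$ with $d\varphi_1=\varphi d$. Then $\varphi_1$
restricts to a map $X_{n-2}\to X_1$ between nonisomorphic
indecomposables. This restriction therefore equals $\psi\iota$ for some
$\psi:W\to X_1$. By naturality of $\delta_p$,
$$
\ov\varphi_1y(p)=I(\psi)\,\delta_p\gamma z(p)
=\delta_p\,P(\psi)\gamma z(p)\in d_p(\ov F_2).
$$
Hence $\ov\varphi c(p)=d_p\ov\varphi_1y(p)=0$. Since $\varphi$ was
arbitrary, $c(p)=0$.

In both cases $\Sigma(W)$ is infinite, contrary to
Proposition~\ref{finite}.
\end{proof}

\section{A partial resolution of singularities}\label{blowup}

We now know that $s$ is $1$ or $2$. The cover $F_1\to L$ gives a closed
embedding
$$
Y=\Proj\Sym_R(L)\subseteq\PP^s_R .
$$
The map $Y\to\Spec R$ is an isomorphism over $U$. Its scheme-theoretic
closed fibre is $E$, with ideal sheaf $\cJ=\m\cO_Y$, and every closed
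point of $Y$ lies on $E$. Coherent sheaves on $\PP^s_R$ have no
cohomology above degree $s$, so $H^s$ is right exact.

\begin{lemma}\label{Y}
The scheme $Y$ is integral, and its local rings at closed points are CM
of dimension three. Moreover:
\begin{enumerate}
\item $H^0(\cO_Y)=R$ and $H^0(\cO_Y(1))=L$;
\item $H^1(\cO_Y)=H^1(\cO_Y(-1))=0$, and $H^2(\cO_Y(j))=0$ for
$j\geq-2$;
\item the canonical sheaf
$\omega_Y=\cExt^s_{\PP^s_R}(\cO_Y,\omega\otimes\cO(-s-1))$ is
$\cO_Y(-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\PP^s_R$, the sheaf $\cO_Y$ is the cokernel of
$X_1\otimes\cO(-1)\to\cO$. Over $U$ the module $X_1$ is a subbundle of
$F_1$ of rank $s$ and determinant $\omega$, and the Koszul complex of
this map resolves $\cO_Y$. By reflexivity the Koszul complex extends to
a complex on $\PP^s_R$, namely
\begin{align*}
0\to\omega\otimes\cO(-1)\to\cO &\qquad\text{if } s=1,\\
0\to\omega\otimes\cO(-2)\to X_1\otimes\cO(-1)\to\cO &\qquad\text{if } s=2.
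\end{align*}
Its terms have depth three with respect to $\m$, its length is at most
two, and its higher homology is $\m$-power torsion. By the acyclicity
lemma it resolves $\cO_Y$, and by the depth lemma $\cO_Y$ has no
$\m$-power torsion. So $U$ is schematically dense in $Y$, and $Y$ is
integral of dimension at most three. At a closed point the terms have
depth $3+s$, so $\cO_Y$ has depth at least three.

Statements (1) and (2) follow from the resolution and the cohomology of
projective space. The terms of the resolution are MCM sheaves, so it
also computes $\omega_Y$. Its dual with respect to
$\omega\otimes\cO(-s-1)$ is isomorphic to its twist by $\cO(-1)$: over
$U$ this is the self-duality of the Koszul complex, and the isomorphism
extends by reflexivity. This gives (3).
\end{proof}

Call a coherent sheaf $\cG$ on $Y$ \emph{$0$-regular} if
$H^1(\cG(-1))=H^2(\cG(-2))=0$. By Mumford's theorem, in the relative
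form of \cite[\S8]{Quillen}, such a sheaf is generated by its global
sections.

\begin{lemma}\label{resolution}
The sheaf $\cJ$ is $0$-regular. Let $e=\dim_k\m/\m^2$, and let $T$ be
the minimal twisted resolution of the reflexive module $\syz\m$. Then
the matrices of $T$ give an exact sequence
\begin{equation}\label{resE}
\cdots\to T_2\otimes\cO_Y(-2)\to T_1\otimes\cO_Y(-1)\to\cO_Y^{\,e}\to
\cO_Y\to\cO_E\to0 .
\end{equation}
\end{lemma}

\begin{proof}
The first statement follows from Lemma~\ref{Y}(2) and the sequence
$0\to\cJ\to\cO_Y\to\cO_E\to0$. The same sequence gives $H^0(\cJ)=\m$.

Let $\cG$ be a torsion-free $0$-regular sheaf, and let $T'\to H^0(\cG)$
be a minimal free cover, with kernel $N$. There is an exact sequence
$$
0\to\cG'\to T'\otimes\cO_Y\to\cG\to0 .
$$
By Lemma~\ref{Y}, its cohomology sequences give $H^1(\cG')=0$ and
$H^2(\cG'(-1))=0$. So $\cG'(1)$ is again torsion-free and $0$-regular.
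Since $\cG$ is torsion-free, $H^0(\cG'(1))$ consists of the elements of
$LT'$ which map to zero in the generic stalk of $\cG$. That is,
$H^0(\cG'(1))=N^+$. Start with $\cG=\cJ$ and iterate.
\end{proof}

\begin{prop}\label{hypersurface}
For every $p\in E$ the ring $\cO_{Y,p}$ is a hypersurface, that is, it
has embedding dimension at most four. It is regular for all but finitely
many $p$.
\end{prop}

\begin{proof}
Put $S=\cO_{Y,p}$ and $N=\syz\m$. The module $\sigma N$ is MCM. By
Lemma~\ref{bijection}, further applications of $\sigma$ do not increase
the number of indecomposable summands. So the modules $\sigma^iN$ lie in
finitely many isomorphism classes, and the ranks of the $T_i$ in
\eqref{resE} are bounded. Hence $\cO_{E,p}$ has bounded Betti numbers
over $S$.

The ring $\cO_{E,p}$ is regular, so $k$ has a finite free resolution
over it. It follows that $k$ too has bounded Betti numbers over $S$. A
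local ring with this property has embedding dimension at most one more
than its depth \cite[\S8.1]{Avramov}.

By \eqref{resE} and Lemma~\ref{homology},
$\Tor_4^S(\cO_{E,p},k)=H_p(\sigma^2N)$. By Proposition~\ref{finite} this
vanishes for all but finitely many $p$. For those $p$ the module
$\cO_{E,p}$ has finite projective dimension over $S$. Then so does $k$,
and $S$ is regular.
\end{proof}

Let $\cN=\cJ/\cJ^2$ be the conormal sheaf of $E$ in $Y$.

\begin{lemma}\label{injective}
The natural map $\m/\m^2\to H^0(\cN)$ is injective.
\end{lemma}

\begin{proof}
We must show that $H^0(\cJ^2)=\m^2$. Let $\cK$ be the kernel of
$\cO_Y^{\,e}\to\cJ$, and let $\cK'$ be the kernel of the induced map
$\cJ^{\oplus e}\to\cJ^2$. Since $H^0(\cJ)=\m$, it suffices to prove that
$H^1(\cK')=0$.

Suppose $s=1$. The Koszul relations give a map
$\bigwedge^2\cO_Y^{\,e}\to\cK'$, which is surjective over $U$. It is
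also surjective at a closed point where $Y$ is regular. Indeed, in a
suitable local basis the map $\cO_Y^{\,e}\to\cJ$ is there
$(y_1,y_2,0,\dots,0)$, with $y_1,y_2$ a regular sequence. So the
cokernel has finite support. As $H^1$ is right exact and $H^1(\cO_Y)=0$,
we get $H^1(\cK')=0$.

Suppose $s=2$. By \eqref{resE}, $\cK\otimes\cJ$ is the cokernel of a map
$T_2\otimes\cJ(-2)\to T_1\otimes\cJ(-1)$. Since $\cJ$ is $0$-regular and
$H^2$ is right exact, $H^1(\cK\otimes\cJ)=0$. The natural map
$\cK\otimes\cJ\to\cK'$ is an isomorphism wherever $\cJ$ is invertible,
hence outside a finite set of closed points. It is therefore surjective
on $H^1$.
\end{proof}

\begin{prop}\label{conormal}
We have $s=2$ and $\cN\cong\cI_\Delta(2)$, where $\cI_\Delta$ is the
ideal sheaf of a subscheme $\Delta\subset E\cong\PP^2_k$ which is either
empty or a single reduced point.
\end{prop}

\begin{proof}
Write $R$ as a quotient of a complete regular local ring $Q$ of
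dimension $e$. Since $R$ is not Gorenstein, $e\geq5$. So
Lemma~\ref{injective} gives
\begin{equation}\label{five}
\dim_kH^0(\cN)\geq5 .
\end{equation}

Let $\cA$ be the ideal sheaf of $Y$ in the regular scheme $\PP^s_Q$. By
Proposition~\ref{hypersurface} this embedding is regular, so $\cA/\cA^2$
is locally free of rank $e+s-3$. The adjunction formula
$\omega_Y\cong\cO_Y(-s-1)\otimes\det(\cA/\cA^2)^{-1}$ and
Lemma~\ref{Y}(3) show that its determinant is $\cO_Y(-s)$. The conormal
sheaf of $E$ in $\PP^s_Q$ is free of rank $e$, so we have an exact
sequence
\begin{equation}\label{consequence}
(\cA/\cA^2)|_E\to\cO_E^{\,e}\to\cN\to0 .
\end{equation}
Outside the finitely many singular points of $Y$, the sheaf $\cN$ is
locally free of rank $3-s$. Comparing ranks, the first map in
\eqref{consequence} is injective. Hence $\cN$ has degree $s$.

If $s=1$, then $\cN$ is a globally generated sheaf of rank two and
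degree one on $\PP^1_k$. So $\dim H^0(\cN)=\chi(\cN)=3$, contrary to
\eqref{five}.

Thus $s=2$. By \eqref{consequence}, $\cN$ has positive depth at every
closed point of $E$. It is invertible outside a finite set, so it is
torsion-free. Therefore $\cN\cong\cI_\Delta(2)$ with $\Delta$ finite. A
subscheme of length at least two imposes at least two conditions on the
six-dimensional space of conics. By \eqref{five}, $\Delta$ has length at
most one.
\end{proof}

\section{The classification}\label{classification}

\begin{thm}\label{main}
Let $(R,\m,k)$ be a complete three-dimensional CM local ring of finite
CM type, with $k$ algebraically closed. If $R$ is not Gorenstein, then
one of the following holds.
\begin{enumerate}
\item $R$ is the even part of a $\mathbb{Z}/2$-graded complete regular
local ring of dimension three whose maximal ideal is generated by odd
elements.
\item $R\cong Q/I_2\left(\begin{smallmatrix}x&y&u\\y&z&v\end{smallmatrix}\right)$,
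where $Q$ is a complete regular local ring with regular system of
parameters $x,y,z,u,v$.
\end{enumerate}
In particular, if $R$ contains a field, of any characteristic, then $R$
is isomorphic to one of the two rings displayed in Theorem~B.
\end{thm}

\begin{proof}
We treat the two cases of Proposition~\ref{conormal} in turn.

Suppose first that $\Delta$ is empty. Then $\cJ$ is invertible, and
$\cJ^i/\cJ^{i+1}\cong\cO_E(2i)$. The line bundle $\cJ^{-1}(2)$ is
trivial on $E$. Since $H^1(\cO_E(2i))=0$, a trivializing section lifts
to every infinitesimal neighbourhood of $E$. By the theorem on formal
functions it lifts to $Y$. The lifted section vanishes at no closed
point, so it gives an isomorphism $\cO_Y(2)\cong\cJ$. Generically this
is multiplication by some nonzero $\lambda\in K$.

The rule $l\cdot l'=\lambda ll'\in H^0(\cJ)=\m$ makes $R\oplus L$ a
commutative $\mathbb{Z}/2$-graded ring. It is complete and local of
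dimension three, with maximal ideal $\m\oplus L$. The products
$l\cdot l'$ span $H^0(\cN)=H^0(\cO_E(2))$, so by Lemma~\ref{injective}
they generate $\m$. Thus the maximal ideal of $R\oplus L$ is generated
by three generators $a,b,c$ of $L$, and (1) holds. If $R$ contains a
field, then $R\oplus L=k[\![a,b,c]\!]$ and $R$ is the first ring of
Theorem~B.

Now suppose that $\Delta=\{p\}$. We first compute $\gr_\m R$. Write
$\cO_{Y,p}=S/(f)$ with $S$ regular of dimension four. The ideal of $E$
in $S$ is generated by two regular parameters $t_1,t_2$, and
$f=\alpha_1t_1+\alpha_2t_2$ for some $\alpha_1,\alpha_2$. The images of
$\alpha_1,\alpha_2$ in $\cO_{E,p}$ form a presentation matrix of
$\cN_p\cong\cI_{\Delta,p}$. Comparing Fitting ideals, they generate the
maximal ideal of $\cO_{E,p}$. Hence
$$
\gr_\cJ\cO_{Y,p}=\cO_{E,p}[t_1,t_2]/(\alpha_1t_1+\alpha_2t_2)
$$
is a domain. Away from $p$ the ideal $\cJ$ is invertible. So the algebra
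$\bigoplus\cJ^i/\cJ^{i+1}$ is torsion-free over $\cO_E$, and is
isomorphic to $\bigoplus\cI_\Delta^i(2i)$.

Choose coordinates $a,b,c$ on $E$ with $p=(0:0:1)$. Then
$G_i=H^0(\cI_\Delta^i(2i))$ is spanned by the monomials of degree $2i$
whose degree in $c$ is at most $i$. So $G=\bigoplus G_i$ is generated in
degree one, and
$$
G=k[a^2,ab,b^2,ac,bc]\cong k[x,y,z,u,v]/I_2(\Phi_0), \qquad
\Phi_0=\begin{pmatrix}x&y&u\\y&z&v\end{pmatrix}.
$$

Consider the ideals $J_i=H^0(\cJ^i)\supseteq\m^i$ of $R$. Each
$J_i/J_{i+1}$ embeds in $G_i$. Since $e\geq5=\dim G_1$,
Lemma~\ref{injective} shows that $\m$ maps onto $G_1$. So $\m^i$ maps
onto $G_i$, and $J_i=\m^i+J_{i+1}$ for all $i$. The $J_i$ have zero
intersection by Krull's theorem in $\cO_{Y,p}$. As $R$ is complete,
Chevalley's lemma gives $J_j\subseteq\m^i$ for $j\gg i$. Therefore
$J_i=\m^i$, and $\gr_\m R\cong G$.

Write $R$ as a quotient of a complete regular local ring $(Q,\n)$ of
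dimension five. The graded free resolution of $G$ over $\gr_\n Q$ lifts
to a free resolution of $R$ over $Q$. By the Hilbert--Burch theorem,
$R=Q/I_2(\Phi)$ for a $2\times3$ matrix $\Phi=(\phi_{ij})$ over $\n$
with linear part $\Phi_0$. In particular
$\phi_{11},\phi_{12},\phi_{13},\phi_{22},\phi_{23}$ generate $\n$, and
$\epsilon=\phi_{21}-\phi_{12}$ lies in $\n^2$. It remains to make
$\epsilon$ zero.

Suppose $\epsilon\in\n^j$ with $j\geq2$, and let $t\in\n^{j-1}$.
\begin{itemize}
\item Adding $t$ times one row to the other changes $\epsilon$ by
$t\phi_{11}$ or by $-t\phi_{22}$.
\item Multiplying the first row by $1+t$ changes $\epsilon$ by
$-t\phi_{12}$.
\item Adding $t$ times the third column to the first or the second
changes $\epsilon$ by $t\phi_{23}$ or by $-t\phi_{13}$.
\end{itemize}
These operations alter the entries of $\Phi$ only by elements of $\n^j$,
so their effects on $\epsilon$ add up modulo $\n^{j+1}$. Five of them
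therefore bring $\epsilon$ into $\n^{j+1}$. Doing this for
$j=2,3,\dots$, the accumulated row and column operations converge to
invertible matrices over $Q$. The limit of $\Phi$ has the same ideal of
minors, the same linear part, and $\phi_{21}=\phi_{12}$. This is (2). If
$R$ contains a field, we may take $Q$ to be a power series ring over
$k$, and $R$ is the second ring of Theorem~B.
\end{proof}

\begin{cor}\label{list}
Let $k$ be algebraically closed of characteristic zero, and let $R$ be a
complete three-dimensional CM local $k$-algebra with residue field $k$.
Then $R$ has finite CM type if and only if it is regular, a simple
hypersurface singularity, or one of the two rings of Theorem~B. In
particular, every such ring of finite CM type has multiplicity at most
four.
\end{cor}

\begin{proof}
Combine Theorem~\ref{main} with Theorems~A and~B.
\end{proof}

\begin{rem}
An excellent CM local ring has finite CM type if and only if its
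completion does \cite{LWascent}. So Corollary~\ref{list} also settles
the question for the local ring of a CM threefold over $k$ at a closed
point. The dimension enters our argument at the start, in the fact that
a single syzygy turns a reflexive module into an MCM module. In higher
dimension the analogue of $F$ is not a linear complex, and the proof
does not apply.
\end{rem}

We finish by identifying the objects of the proof for the two rings of
Theorem~B, in characteristic zero. Their indecomposable MCM modules are
listed in \cite[Ch.~16]{Yoshino} and \cite[\S3]{Leuschke}.

\begin{eg}
For the cone over the Veronese surface, $L\cong\omega$. The chain
\eqref{chain} is $R$, $\syz\omega$, $\omega$, and it contains every
indecomposable MCM module. The scheme $\Delta$ is empty, and $Y$ is the
usual resolution, in which $E$ has normal bundle $\cO_E(-2)$.
\end{eg}

\begin{eg}
For the cone over the cubic scroll, $L\cong\syz\omega$. The chain
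\eqref{chain} is $R$, $\syz L$, $\omega$. The two other indecomposable
MCM modules are $L$ and $L^\vee$. They are interchanged by $\sigma$,
since $(L^\vee)^+\cong\omega$. Here $\Delta$ is a point, and the local
equation $\alpha_1t_1+\alpha_2t_2$ found in the proof of
Theorem~\ref{main} shows that $Y$ has a single ordinary double point.
\end{eg}

\begin{thebibliography}{99}

\bibitem{Auslander}
M.~Auslander, \emph{Isolated singularities and existence of almost split
sequences}, Representation Theory II (Ottawa, 1984), Lecture Notes in
Math. 1178, Springer, 1986, 194--242.

\bibitem{AR}
M.~Auslander and I.~Reiten, \emph{The Cohen--Macaulay type of
Cohen--Macaulay rings}, Adv. Math. \textbf{73} (1989), 1--23.

\bibitem{Avramov}
L.~L. Avramov, \emph{Infinite free resolutions}, Six Lectures on
Commutative Algebra, Progr. Math. 166, Birkh\"auser, 1998, 1--118.

\bibitem{BGS}
R.-O. Buchweitz, G.-M. Greuel, and F.-O. Schreyer,
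\emph{Cohen--Macaulay modules on hypersurface singularities II}, Invent.
Math. \textbf{88} (1987), 165--182.

\bibitem{Carlson}
J.~F. Carlson, \emph{The variety of an indecomposable module is
connected}, Invent. Math. \textbf{77} (1984), 291--299.

\bibitem{Cutkosky}
S.~Cutkosky, \emph{Elementary contractions of Gorenstein threefolds},
Math. Ann. \textbf{280} (1988), 521--525.

\bibitem{EH}
D.~Eisenbud and J.~Herzog, \emph{The classification of homogeneous
Cohen--Macaulay rings of finite representation type}, Math. Ann.
\textbf{280} (1988), 347--352.

\bibitem{Herzog}
J.~Herzog, \emph{Ringe mit nur endlich vielen Isomorphieklassen von
maximalen, unzerlegbaren Cohen--Macaulay-Moduln}, Math. Ann.
\textbf{233} (1978), 21--34.

\bibitem{HSV}
J.~Herzog, A.~Simis, and W.~V. Vasconcelos, \emph{Approximation
complexes of blowing-up rings}, J. Algebra \textbf{74} (1982), 466--493.

\bibitem{Knorrer}
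H.~Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface
singularities I}, Invent. Math. \textbf{88} (1987), 153--164.

\bibitem{Leuschke}
G.~J. Leuschke, \emph{Endomorphism rings of finite global dimension},
Canad. J. Math. \textbf{59} (2007), 332--342.

\bibitem{LWascent}
G.~J. Leuschke and R.~Wiegand, \emph{Ascent of finite Cohen--Macaulay
type}, J. Algebra \textbf{228} (2000), 674--681.

\bibitem{LW}
G.~J. Leuschke and R.~Wiegand, \emph{Cohen--Macaulay Representations},
Math. Surveys Monogr. 181, Amer. Math. Soc., 2012.

\bibitem{Mori}
S.~Mori, \emph{Threefolds whose canonical bundles are not numerically
effective}, Ann. of Math. (2) \textbf{116} (1982), 133--176.

\bibitem{Quillen}
D.~Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math.
341, Springer, 1973, 85--147.

\bibitem{Schreyer}
F.-O. Schreyer, \emph{Finite and countable CM-representation type},
Singularities, Representation of Algebras, and Vector Bundles, Lecture
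Notes in Math. 1273, Springer, 1987, 9--34.

\bibitem{Tate}
J.~Tate, \emph{Homology of Noetherian rings and local rings}, Illinois
J. Math. \textbf{1} (1957), 14--27.

\bibitem{Yoshino}
Y.~Yoshino, \emph{Cohen--Macaulay Modules over Cohen--Macaulay Rings},
London Math. Soc. Lecture Note Ser. 146, Cambridge Univ. Press, 1990.

\end{thebibliography}

\end{document}
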